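\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lp}{\mathsf{OPT}_{\mathrm{LP}}}
\newcommand{\LP}{\operatorname{LP}}
\newcommand{\ball}{\operatorname{Ball}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}

\title{A Constant-Factor Approximation for Minimum-Cost\\
$k$-Vertex-Connected Subgraph, for Every $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the $k$-Connected Subgraph problem, the input is an $n$-vertex graph with edge costs, and the goal is to buy a cheapest spanning subgraph that has no vertex-cut of size less than $k$. The edge-connectivity version has long had a $2$-approximation. For the vertex version, the best general ratio known to us is $O(\log k\cdot\log\frac{n}{n-k})$ (Nutov, Combinatorica 2014). For arbitrary costs, a ratio independent of $k$ was known only in undirected graphs with $n=\Omega(k^3)$ (Cheriyan and V\'egh, SICOMP 2014; Fukunaga, Nutov and Ravi, SICOMP 2015).

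We give a deterministic polynomial-time algorithm whose approximation ratio is an absolute constant, for all $n$ and $k$, in both directed and undirected graphs. It also shows that the standard set-pair relaxation has constant integrality gap. The proof borrows a principle from recent fast algorithms for Global Minimum Vertex-Cut: vertices on the small side of a cut have nearly equal neighborhoods. We use it to eliminate, at constant cost, the cuts on which iterative rounding fails.
\end{abstract}

\tableofcontents

\section{Introduction}

A directed graph with more than $k$ vertices is \emph{$k$-connected} if it stays strongly connected after the removal of any set of fewer than $k$ vertices. The definition for undirected graphs is analogous. There are two basic algorithmic questions about this notion. One is how quickly the smallest vertex-cut of a graph can be found; this is the Global Minimum Vertex-Cut problem, studied by Chuzhoy and Trabelsi~\cite{CT25}. The other is how cheaply all small vertex-cuts can be destroyed. This is the \emph{$k$-Connected Subgraph} problem: given a $k$-connected graph $G=(V,E)$ with costs $c_e\geq 0$ on its edges, find a minimum-cost set $H\subseteq E$ such that $(V,H)$ is $k$-connected.

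Both questions share a difficulty that is absent for edge-cuts. Any fixed vertex lies on one side of every edge-cut, so a global edge-connectivity problem splits into two rooted problems. This is the first step of the almost-linear time algorithm for directed minimum edge-cut~\cite{FLSW26}, and it also yields a $2$-approximation for the cheapest $k$-edge-connected spanning subgraph~\cite{KV94}. For vertex-cuts, the chosen root may lie in the separator. An algorithm that looks for one cut can pick the root at random. An algorithm that must destroy \emph{all} small cuts cannot, since any $k-1$ roots may lie in one separator together. So although the rooted design problem can be solved exactly~\cite{FT89}, this reduction only gives an $O(k)$-approximation. This leaves the following long-standing question (see the survey~\cite{Nut18}).

\begin{center}
\textit{\textbf{Q1:} Does $k$-Connected Subgraph admit a constant-factor approximation for all $k$?}
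\end{center}

We show that it does, in both directed and undirected graphs. Our starting point is a structural fact that drives the cut algorithms of~\cite{LNP21,CT25}. Our result concerns the design problem only: it does not improve the running time of those algorithms.

\subsection{Overview of Previous Related Work}

\paragraph{Arbitrary $k$.}
Following work of Cheriyan, Vempala and Vetta~\cite{CVV03} and of Kortsarz and Nutov~\cite{KN05}, Fakcharoenphol and Laekhanukit~\cite{FL12} obtained the ratio $O(\log^2k)$ for directed and undirected graphs. Nutov~\cite{Nut14} improved it to $O(\log k\cdot\log\frac{n}{n-k})$, which is the best previous bound that we know of. These algorithms raise the connectivity by one unit at a time, and the factor $\log k$ is the resulting harmonic sum.

\paragraph{Undirected graphs and small $k$.}
Cheriyan and V\'egh~\cite{CV14} gave a $6$-approximation for undirected graphs with $n=\Omega(k^4)$. Fukunaga, Nutov and Ravi~\cite{FNR15} relaxed the condition to $n=\Omega(k^3)$, and Nutov~\cite{Nut22} reduced the ratio to $4+\epsilon$ when $n$ is large enough in terms of $k$ and $\epsilon$. The algorithm of~\cite{CV14} is the closest predecessor of ours: it solves rooted instances until iterative rounding becomes applicable. We follow this two-part plan, with a different preprocessing and a different rounding theorem.

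\paragraph{Iterative rounding.}
The set-pair relaxation comes from the work of Frank and Jord\'an~\cite{FJ95}. Jain's method~\cite{Jai01} requires that every extreme point have a large coordinate. Melkonian and Tardos~\cite{MT04} proved this for directed edge-cuts. For set-pairs, Cheriyan, Vempala and Vetta~\cite{CVV06} obtained the ratio $O(\sqrt{n/\epsilon})$ when $k\leq(1-\epsilon)n$. Without preprocessing, a large coordinate need not exist: there are extreme points all of whose fractional coordinates are $O(1/\sqrt k)$~\cite{ACL13}; see also~\cite{Gab07}.

\paragraph{Computing minimum vertex-cuts.}
Li et al.~\cite{LNP21} observed that a vertex on the small side of a minimum vertex-cut is adjacent to almost all of the separator. Chuzhoy and Trabelsi~\cite[Claim 2.2]{CT25} extended this to vertex weights in their algorithm that breaks the $O(mn)$ bound; see~\cite{CMT26} for directed graphs. Clustering vertices by the similarity of their neighborhoods was introduced to this area in~\cite{BJMY25} and developed in~\cite{JNSY25}. Our distance function is a variant of the one used there.

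\subsection{Our Results and Techniques}

Let $\lp$ denote the optimal value of the set-pair relaxation, which we recall in Section~\ref{sec:prelim}. It is a lower bound on the cost of every feasible solution.

\begin{theorem}\label{thm:main}
There is a deterministic polynomial-time algorithm that, given an integer $k\geq1$ and a $k$-connected directed graph with non-negative edge costs, computes a $k$-connected spanning subgraph of cost at most $1200\cdot\lp$. For undirected graphs, there is a deterministic polynomial-time $2400$-approximation algorithm.
\end{theorem}

We have not optimized the constants. The directed problem is APX-hard already for $k=1$~\cite{KRY95}. Since the guarantee is relative to the relaxation, we also obtain a fractional packing theorem, in the spirit of tree packing for edge-connectivity.

\begin{corollary}\label{cor:packing}
If a directed graph is $K$-connected and $1\leq k\leq K$, then there is a distribution over its $k$-connected spanning subgraphs in which every edge appears with probability at most $1200k/K$.
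\end{corollary}

We now describe the proof informally. A violated constraint is a pair $(L,R)$ of vertex sets, such that no purchased edge goes from $L$ to $R$, and the separator $S=V\setminus(L\cup R)$ has fewer than $k$ vertices. Assume for now that $k\ll n$, and that most pairs of vertices have very different neighborhoods.

\paragraph{Where iterative rounding fails.}
The tight constraints that define an extreme point can be arranged into two forests: the pairs with small $L$, and the pairs with small $R$. Each forest alone would give a totally unimodular system. We show that the usual counting argument can only fail if, many times over, a chain of one forest absorbs the small side of a leaf of the other forest. A leaf can be absorbed into the \emph{side} of only one chain, but it can be absorbed into the \emph{separators} of many. However, if every leaf has $\Omega(k)$ vertices on its small side, then each separator has room for only $O(1)$ leaves. So it is enough to eliminate the \emph{thin} pairs, whose small side has at most $r$ vertices, for some $r=\Theta(k)$.

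\paragraph{Eliminating the thin pairs.}
Once all degrees are at least $k$, the small side of a thin pair has diameter less than $r$ in the neighborhood distance. If every ball of radius $r$ has at most $r$ vertices, then the union of two intersecting thin sides is thin, and all thin pairs can be covered by one integral LP. Otherwise, some ball has more than $r$ vertices. All thin sides that touch it lie in the ball of twice the radius, so one rooted instance covers them, and the ball can be discarded. After $O(1)$ such rounds we have discarded $k$ vertices, and these serve as a root for all remaining thin pairs.

\paragraph{The general case.}
Two complications remain. First, almost all vertices may share almost all of their neighbors, and then the correct scale for $r$ is much smaller than $k$. Second, when $k$ is close to $n$, there may be many such groups of vertices, each with its own scale. We call these groups \emph{blocks}. They are disjoint, so they can all be preprocessed at constant total cost, and we show that a chain can absorb only $O(1)$ leaves from blocks other than its own.

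\paragraph{Organization.}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:alg} describes the algorithm and its first step, and derives Theorem~\ref{thm:main} from two technical theorems, which are proved in Sections~\ref{sec:step2} and~\ref{sec:step3}. The standard polyhedral arguments appear in Appendix~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G=(V,E)$ is a $k$-connected directed graph on $n$ vertices. We may assume that $G$ is simple, by keeping the cheapest of any parallel edges. We denote
\[\tau=n-k\geq 1 .\]

\subsection{Pairs and the LP Relaxation}

A \emph{pair} $P=(L_P,R_P)$ consists of two disjoint subsets of $V$, its \emph{tail} $L_P$ and its \emph{head} $R_P$. Its \emph{requirement} is $p(P)=|L_P|+|R_P|-\tau$. An edge $(u,y)$ \emph{covers} $P$ if $u\in L_P$ and $y\in R_P$, and $\delta(P)$ is the set of edges of $G$ that cover $P$. The set-pair relaxation is
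\[
\lp=\min\Big\{c\cdot x \;:\; x\in[0,1]^E,\ \ x(\delta(P))\geq p(P)\text{ whenever }L_P,R_P\neq\emptyset\Big\}.
\]
To see that it is a relaxation, take $k$ internally disjoint paths from a vertex of $L_P$ to a vertex of $R_P$ in a $k$-connected subgraph. At least $k-(n-|L_P|-|R_P|)=p(P)$ of them stay inside $L_P\cup R_P$, and each of these contains its own edge of $\delta(P)$.

We fix an optimal solution $x^*$, which is only used in the analysis. For $U\subseteq V$, let $c^+(U)$ be the sum of $c_ex^*_e$ over all edges $e=(u,y)$ with $u\in U$. Thus $c^+(V)=\lp$.

A pair $P$ is \emph{deficient} for $H\subseteq E$ if $L_P,R_P\neq\emptyset$, $p(P)\geq1$, and no edge of $H$ covers $P$. A vertex-cut of size less than $k$ in $(V,H)$ defines a deficient pair. So if no pair is deficient, then $(V,H)$ is $k$-connected. Adding edges to $H$ never creates deficient pairs.

Reversing all edges and exchanging the tail and the head of every pair maps the problem to itself. We use the term \emph{mirror} for the image of a definition or a statement under this symmetry.

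For a family $\cP$ of deficient pairs, let $\LP(\cP)$ be the program
\[\min\{c\cdot x: x\geq0,\ x(\delta(P))\geq p(P)\text{ for all }P\in\cP\}.\]
Note that $x^*$ is feasible for it.

\begin{claim}\label{claim:sep}
Let $\cC$ be an explicitly given collection of vertex sets, and let $\cP$ consist of the pairs that are deficient for $H$ and whose tail lies in a member of $\cC$. Then an optimal extreme point of $\LP(\cP)$ can be computed in polynomial time.
\end{claim}
\begin{proof}
By~\cite{GLS88}, it is enough to separate. Fix $C\in\cC$, $u\in C$ and $y\in V$. Build a network with arcs $(s,v^{\rm out})$ for $v\in C$ and $(v^{\rm in},t)$ for $v\in V$. They have capacity $1$, except that $(s,u^{\rm out})$ and $(y^{\rm in},t)$ have infinite capacity. The arc $(v^{\rm out},v'^{\,\rm in})$ has infinite capacity if $v=v'$ or $(v,v')\in H$, and capacity $x_{(v,v')}$ if $(v,v')\in E\setminus H$. Its finite cuts correspond to the pairs $P$ that are not covered by $H$ and have $u\in L_P\subseteq C$ and $y\in R_P$. The value of the cut is $|C|+n-\tau+x(\delta(P))-p(P)$. We compute a minimum cut for every choice of $C$, $u$ and $y$.
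\end{proof}

\subsection{Uncrossing}

We write $P\preceq Q$ if $L_P\subseteq L_Q$ and $R_P\supseteq R_Q$, and we let
\[P\wedge Q=(L_P\cap L_Q,\,R_P\cup R_Q),\qquad P\vee Q=(L_P\cup L_Q,\,R_P\cap R_Q).\]
If $H$ covers neither $P$ nor $Q$, then it covers neither $P\wedge Q$ nor $P\vee Q$. Two pairs \emph{tail-cross} if they are incomparable and their tails intersect. They \emph{cross} if, in addition, their heads intersect.

Given a solution $x$ of $\LP(\cP)$, let $E_x$ be its support and let $\chi(P)$ be the indicator vector of $\delta(P)\cap E_x$. A pair $P\in\cP$ is \emph{tight} if $x(\delta(P))=p(P)$. The next lemma is standard~\cite{Jai01,CVV06}; we prove it in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:uncross}
Let ``conflict'' stand for one of the relations ``cross'' and ``tail-cross''. Suppose that, whenever $P,Q\in\cP$ conflict, each of $P\wedge Q$ and $P\vee Q$ either belongs to $\cP$ or has requirement at most $0$. Then for every extreme point $x$ of $\LP(\cP)$ there is a family $\cF$ of $|E_x|$ tight pairs, no two of which conflict, whose vectors $\chi(P)$ are linearly independent.
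\end{lemma}

Consider a family of deficient pairs in which no two members tail-cross. The members above any given member form a chain. So the family is a rooted forest, in which the \emph{parent} of $Q$ is the smallest member $P\succ Q$. Any two members with intersecting tails are an ancestor and a descendant. If an edge covers $P_1$ and $P_3$, and $P_1\preceq P_2\preceq P_3$, then it covers $P_2$ too. Therefore \emph{the members covered by an edge form an upward path in the forest}.

\subsection{Covering Rooted Families}

The following lemma is a form of Frank's theorem on rooted connectivity~\cite{FT89,Fra09}. It is also proved in Appendix~\ref{sec:app}.

\begin{lemma}\label{lem:cover}
Let $\cC$ and $\cP$ be as in Claim~\ref{claim:sep}. Suppose that every member of $\cC$ has at most $\tau$ vertices, and that whenever $P,Q\in\cP$ have intersecting tails, $L_P\cup L_Q$ lies in a member of $\cC$. Then an edge set that covers all pairs of $\cP$ and has cost at most $c^+(\bigcup_{C\in\cC}C)$ can be computed in polynomial time.
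\end{lemma}

The lemma always applies to $\cC=\{C\}$ with $|C|\leq\tau$. Adding the resulting edges to $H$ is called \emph{clearing} $C$. It costs at most $c^+(C)$, and afterwards no deficient pair has its tail inside $C$.

\section{The Algorithm}\label{sec:alg}

The algorithm builds an edge set $H$ in three steps. Step 1 ensures that all degrees are at least $k$, Step 2 eliminates the thin pairs, and Step 3 performs iterative rounding.

\subsection{Step 1: Degrees and the Neighborhood Distance}

Let $H_0$ consist of the $k$ cheapest outgoing edges and the $k$ cheapest incoming edges of every vertex. Since $x^*\leq1$, and $x^*$ gives every vertex out-degree and in-degree at least $k$, we have $c(H_0)\leq2\lp$. From now on $H\supseteq H_0$. All definitions in this section refer to $H_0$, and do not change as $H$ grows.

Define the sets of non-neighbors
\[M^+(u)=\{y\neq u:(u,y)\notin H_0\},\qquad M^-(y)=\{u\neq y:(u,y)\notin H_0\}.\]
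Each of them has at most $\tau-1$ vertices. If $P$ is deficient, then $R_P\subseteq M^+(u)$ for all $u\in L_P$, and $L_P\subseteq M^-(y)$ for all $y\in R_P$. In particular, $|L_P|,|R_P|<\tau$. For $u,v\in V$, let
\[d(u,v)=\tau-|M^+(u)\cap M^+(v)|,\qquad \ball(u,r)=\{v: d(u,v)<r\}.\]
Note that $d(u,u)>0$. Part (c) of the next claim is our counterpart of~\cite[Claim 2.2]{CT25}.

\begin{claim}\label{claim:dist}
For all $u,v,w\in V$:
(a) $|M^+(v)\setminus M^+(u)|\leq d(u,v)$;
(b) $d(u,w)\leq d(u,v)+d(v,w)$; and
(c) if $P$ is deficient and $u,v\in L_P$, then $d(u,v)<|L_P|$.
\end{claim}
\begin{proof}
Part (a) holds since $|M^+(v)|\leq\tau$. For (b), the set $M^+(u)\cap M^+(v)$ has $\tau-d(u,v)$ vertices, and by (a) at most $d(v,w)$ of them lie outside $M^+(w)$. For (c), $d(u,v)\leq\tau-|R_P|<|L_P|$.
\end{proof}

The \emph{scale} $\rho(u)$ of a vertex $u$ is the $(\tau+1)$-st smallest of the $n$ values $d(u,v)$, $v\in V$. Thus
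\begin{equation}\label{eq:scale}
|\ball(u,\rho(u))|\leq\tau\qquad\text{and}\qquad\rho(v)\leq\rho(u)+d(u,v).
\end{equation}
We fix a set $X(u)$ of exactly $\tau$ vertices $v$ with $d(u,v)\leq\rho(u)$, and for $y\in V$ we let
\[a_u(y)=|X(u)\setminus M^-(y)|.\]
The following claim says that $X(u)$ and $M^+(u)$ are almost completely non-adjacent to each other, and that this uses up almost all non-neighbors of $M^+(u)$.

\begin{claim}\label{claim:count}
For all $u,y\in V$:
\begin{gather}
\sum_{y'\in M^+(u)}a_u(y')\leq\tau\rho(u),\label{eq:c1}\\
|M^-(y)\setminus X(u)|\leq a_u(y),\label{eq:c2}\\
\sum_{v\notin X(u)}|M^+(v)\cap M^+(u)|\leq\tau\rho(u).\label{eq:c3}
\end{gather}
\end{claim}
\begin{proof}
The sum in \eqref{eq:c1} equals $\sum_{v\in X(u)}|M^+(u)\setminus M^+(v)|$, and each term is at most $\rho(u)$. Inequality \eqref{eq:c2} holds since $|M^-(y)|\leq\tau=|X(u)|$. The sum in \eqref{eq:c3} equals $\sum_{y'\in M^+(u)}|M^-(y')\setminus X(u)|$, so \eqref{eq:c3} follows from the other two inequalities.
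\end{proof}

\subsection{Centers and Blocks}

Let $\theta=\tau/24$. A vertex $u$ is \emph{crowded} if $\rho(u)\leq\theta$. We scan the crowded vertices in non-decreasing order of their scales, and declare $z$ to be a \emph{center} if $X(z)$ is disjoint from $X(z')$ for every earlier center $z'$. For a center $z$, we define its \emph{block} $B_z$ and a set $T_z$ by
\[B_z=\{v: d(z,v)\leq3\theta\},\qquad T_z=\{y: 2\rho(z)<a_z(y)\leq3\tau/4\}.\]
Note that $X(z)\subseteq B_z$.

\begin{claim}\label{claim:blocks}
The following hold.
\begin{enumerate}
\item[(a)] For every crowded vertex $u$ there is a center $z$ with $d(u,z)\leq2\theta$ and $\rho(z)\leq\rho(u)$.
\item[(b)] The blocks are pairwise disjoint, and $\rho(v)\geq\rho(z)$ for all $v\in B_z$.
\item[(c)] $|B_z\setminus X(z)|\leq2\rho(z)$.
\item[(d)] $|T_z|\leq\tau$, and every vertex lies in at most $3$ of the sets $T_z$.
\end{enumerate}
\end{claim}
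\begin{proof}
(a) The set $X(u)$ meets $X(z)$ for a center $z$ that was scanned no later than $u$. Then $d(u,z)\leq\rho(u)+\rho(z)\leq2\theta$.

(b) Let $z\neq z'$ be centers. Since $X(z)$ and $X(z')$ are disjoint, every vertex $y$ has $a_z(y)+a_{z'}(y)\geq2\tau-|M^-(y)|\geq\tau$. Summing over $y\in M^+(z)\cap M^+(z')$ and using \eqref{eq:c1}, we get that this intersection has at most $2\theta$ vertices. So $d(z,z')\geq22\theta$, and the blocks are disjoint. Let $v\in B_z$. If $v$ is not crowded, then $\rho(v)>\theta\geq\rho(z)$. Otherwise, the center given by (a) is within distance $5\theta$ of $z$, so it is $z$.

(c) Every $v\in B_z$ has $|M^+(v)\cap M^+(z)|\geq\tau-3\theta\geq\tau/2$. Now apply \eqref{eq:c3}.

(d) By \eqref{eq:c1}, $|T_z\cap M^+(z)|\leq\tau/2$. Every $y\in T_z$ lies in $M^+(v)$ for at least $\tau/4$ vertices $v\in X(z)$, and $\sum_{v\in X(z)}|M^+(v)\setminus M^+(z)|\leq\tau\rho(z)$. So $|T_z\setminus M^+(z)|\leq4\rho(z)\leq\tau/6$. Finally, $M^-(y)$ has fewer than $\tau$ vertices, so it contains at least $\tau/4$ vertices of at most $3$ of the disjoint sets $X(z)$.
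\end{proof}

\subsection{The Two Main Technical Theorems}

\begin{definition}[A good edge set]
A set $H\supseteq H_0$ is \emph{good} if every pair $P$ that is deficient for $H$ has the following three properties, as well as their mirrors.
\begin{enumerate}
\item[(P1)] If $|L_P|\leq\theta/2$, then there is a center $z$ such that $L_P\subseteq B_z$, $L_P\cap X(z)\neq\emptyset$, and $|L_P|>\rho(z)/2$.
\item[(P2)] $L_P\not\subseteq X(z)$ for every center $z$.
\item[(P3)] $R_P\not\subseteq T_z$ for every center $z$.
\end{enumerate}
\end{definition}

The mirrored properties refer to the distance, scales and centers of the reversed instance. Every superset of a good set is good.

\begin{theorem}[Step 2]\label{thm:step2}
A good set $H$ with $c(H\setminus H_0)\leq122\cdot\lp$ can be computed in polynomial time.
\end{theorem}

\begin{theorem}[Step 3]\label{thm:step3}
Let $H$ be a good set, and let $\cP$ be the family of all pairs that are deficient for $H$. If $\cP\neq\emptyset$, then every extreme point $x$ of $\LP(\cP)$ has a coordinate $x_e\geq1/1024$.
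\end{theorem}

\subsection{Completing the Proof of Theorem~\ref{thm:main}}

We compute a good set $H$ using Theorem~\ref{thm:step2}. While the family $\cP$ of deficient pairs is non-empty, we compute an optimal extreme point $x$ of $\LP(\cP)$ using Claim~\ref{claim:sep} with $\cC=\{V\}$, and add to $H$ an edge $e$ with $x_e\geq1/1024$. An edge in the support of an extreme point covers a member of $\cP$, so $e$ is new. Hence there are at most $|E|$ iterations, and at the end $(V,H)$ is $k$-connected.

No pair that remains deficient is covered by $e$. So setting $x_e$ to $0$ gives a feasible solution for the next iteration, and the LP value drops by at least $c_e/1024$. The initial LP value is at most $\lp$. The total cost is therefore at most $(2+122+1024)\lp\leq1200\cdot\lp$.

Given an undirected instance, we replace every edge by two opposite directed edges of the same cost. This at most doubles the optimum. The undirected edges underlying a $k$-connected directed solution form a $k$-connected subgraph of no larger cost. This completes the proof of Theorem~\ref{thm:main}.

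\begin{proof}[Proof of Corollary~\ref{cor:packing}]
Consider a pair with a non-empty tail and head that omits $s<k$ vertices. It is covered by at least $K-s$ edges, and $\frac kK(K-s)\geq k-s$. So $x\equiv k/K$ is feasible for the relaxation. By Theorem~\ref{thm:main}, for every $c\geq0$ some $k$-connected spanning subgraph costs at most $1200\frac kK\,c(E)$. The corollary follows from the minimax theorem.
\end{proof}

\section{Step 2: Eliminating the Thin Pairs}\label{sec:step2}

In this section we prove Theorem~\ref{thm:step2}. The main tool is the following procedure. Its input is a set $U\subseteq V$ and a number $r>0$, such that $2r\leq\rho(u)$ for all $u\in U$.

\begin{center}\fbox{\begin{minipage}{0.9\textwidth}
\textsc{Procedure Thin}$(U,r)$
\begin{enumerate}
\item Set $W=U$.
\item While $|W|>\tau$ and some $u\in W$ has $|\ball(u,r)\cap W|>r$:\\
clear the set $\ball(u,2r)\cap W$, and then delete $\ball(u,r)$ from $W$.
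\item If $|W|\leq\tau$, clear $W$. Otherwise, apply Lemma~\ref{lem:cover} to $\cC=\{\ball(u,r)\cap W: u\in W\}$, and add the resulting edges to $H$.
\end{enumerate}
\end{minipage}}\end{center}

\begin{claim}\label{claim:thin}
All applications of Lemma~\ref{lem:cover} in the procedure are valid. When it terminates, no deficient pair $P$ has $L_P\subseteq U$ and $|L_P|\leq r$.
\end{claim}
\begin{proof}
The sets cleared in the loop have at most $\tau$ vertices, by \eqref{eq:scale}. Suppose that the loop ends with $|W|>\tau$. Then every member of $\cC$ has at most $r\leq\tau$ vertices. Let $P$ and $Q$ be deficient pairs whose tails lie in members of $\cC$ and share a vertex $u$. Both tails have at most $r$ vertices, so by Claim~\ref{claim:dist}(c) both lie in $\ball(u,r)\cap W$. Hence Lemma~\ref{lem:cover} applies.

Now suppose that a pair $P$ with $L_P\subseteq U$ and $|L_P|\leq r$ is deficient at the end. If some vertex $v\in L_P$ was deleted from $W$, consider the first iteration in which this happened, and let $u$ be its vertex. Every $v'\in L_P$ has $d(u,v')\leq d(u,v)+d(v,v')<2r$, so $L_P$ lay in the set that was cleared, a contradiction. Otherwise $L_P$ lies in the final set $W$, and in $\ball(u,r)$ for any $u\in L_P$. Then $P$ was covered in the last step, which is again a contradiction.
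\end{proof}

Starting from $H=H_0$, we perform the following four operations.

\paragraph{Operation 1.}
For every center $z$, clear the sets $X(z)$ and $B_z\setminus X(z)$. By Claim~\ref{claim:blocks}, these sets are disjoint and have at most $\tau$ vertices each. The total cost is at most $\lp$.

\paragraph{Operation 2.}
For every center $z$, apply the mirror of clearing to $T_z$, so that no deficient pair has its head inside $T_z$. By Claim~\ref{claim:blocks}(d), this is valid and the total cost is at most $3\lp$.

\paragraph{Operation 3.}
For every center $z$, run \textsc{Thin}$(B_z,\rho(z)/2)$. The input is valid by Claim~\ref{claim:blocks}(b). Every iteration of the loop deletes more than $\rho(z)/2$ vertices, and $|B_z|\leq\tau+2\rho(z)$, so there are at most $4$ iterations. The cost is at most $5c^+(B_z)$ for each block, and at most $5\lp$ in total.

\paragraph{Operation 4.}
Run \textsc{Thin}$(U,r)$, where $U$ is the set of vertices that are not crowded, and $r=\theta/2=\tau/48$. To bound the cost, suppose that a vertex $v$ lies in the cleared set in $j$ iterations of the loop. The sets deleted in these iterations are disjoint, have more than $r$ vertices each, and lie in $\ball(v,3r)$. Every $v'\in\ball(v,3r)$ has $|M^+(v)\cap M^+(v')|>15\tau/16$, while
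\[\sum_{v'\in V}|M^+(v)\cap M^+(v')|=\sum_{y\in M^+(v)}|M^-(y)|<\tau^2 .\]
So $jr<16\tau/15$, which gives $j\leq51$. Including the last step of the procedure, the cost is at most $52\lp$.

\medskip
Operations 1 and 2 ensure Properties (P2) and (P3). To verify (P1), let $P$ be a deficient pair with $|L_P|\leq\theta/2$. By Operation 4, $L_P$ contains a crowded vertex. Claims~\ref{claim:blocks}(a) and~\ref{claim:dist} then give $L_P\subseteq B_z$ for some center $z$. By Operation 1, $L_P$ meets $X(z)$, and by Operation 3, $|L_P|>\rho(z)/2$.

Finally, we perform the mirrors of the four operations. The total cost is at most $2\cdot61\cdot\lp$. This completes the proof of Theorem~\ref{thm:step2}.

\section{Step 3: Iterative Rounding}\label{sec:step3}

In this section we prove Theorem~\ref{thm:step3}. If two deficient pairs $P,Q$ cross, then $P\wedge Q$ and $P\vee Q$ have non-empty tails and heads and are not covered by $H$. So Lemma~\ref{lem:uncross} applies. It provides a family $\cF$ of $|E_x|$ tight pairs, no two of which cross, whose vectors are linearly independent.

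\subsection{The Two Forests}

Let $\cA=\{P\in\cF:|L_P|\leq|R_P|\}$ and $\cB=\cF\setminus\cA$. Then:
\begin{enumerate}
\item[(F1)] every $P\in\cA$ has $|R_P|>\tau/2$, and every $P\in\cB$ has $|L_P|>\tau/2$;
\item[(F2)] there are no $P\in\cB$ and $Z\in\cA$ with $P\preceq Z$.
\end{enumerate}
We use nothing else about the partition. So the mirror of each statement below, with $\cA$ and $\cB$ exchanged, holds too.

If the tails of two members of $\cA$ share a vertex $u$, then both heads lie in $M^+(u)$, and by (F1) they intersect. Hence no two members of $\cA$ tail-cross, and $\cA$ is a forest, as described in Section~\ref{sec:prelim}. By symmetry, $\cB$ is a forest in which heads grow and tails shrink towards the roots, and in which any two members with intersecting heads are an ancestor and a descendant. Let $\ell_\cA$ and $\ell_\cB$ be the numbers of leaves of the two forests.

A \emph{link} $(P,Q)$ of a forest consists of a member $P$ that has exactly one child, together with this child $Q$. We say that a link $(P,Q)$ of $\cB$ \emph{absorbs} a leaf $Z$ of $\cA$ if
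\[L_Z\subseteq L_Q\setminus L_P\qquad\text{and}\qquad R_Q\subseteq R_Z .\]

\begin{observation}\label{obs:absorb}
Let $(P,Q)$ be a link of $\cB$. If some edge covers both $Q$ and a member of $\cA$, but does not cover $P$, then the link absorbs a leaf of $\cA$.
\end{observation}
\begin{proof}
Let $(u,y)$ be this edge, and let $Z\in\cA$ be covered by it. Since $y\in R_Q\subseteq R_P$, we have $u\notin L_P$. The pairs $Z$ and $Q$ have intersecting tails and intersecting heads, so they are comparable, and $Z\preceq Q$ by (F2). The pairs $Z$ and $P$ are incomparable, by (F2) and because $u\in L_Z\setminus L_P$. Their heads share $y$, so their tails are disjoint. Hence the link absorbs every leaf in the subtree of $Z$.
\end{proof}

\subsection{Bounding the Number of Absorbing Links}

The following lemma is the heart of the analysis. It is the only place where we use the assumption that $H$ is good.

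\begin{lemma}\label{lem:links}
At most $\ell_\cA+1008\,\ell_\cB$ links of $\cB$ absorb a leaf of $\cA$.
\end{lemma}

We first associate a matching with each center. Say that $v$ is \emph{joined} to $y$ if $v=y$ or $(v,y)\in H$. In a deficient pair, no vertex of the tail is joined to a vertex of the head.

\begin{observation}\label{obs:matching}
For every center $z$, there is an injection $\mu_z$ into $M^+(z)$, defined on at least $\tau-\rho(z)$ vertices of $X(z)$, such that $v$ is always joined to $\mu_z(v)$.
\end{observation}
\begin{proof}
For any $v\in X(z)$ we have $|M^+(z)|\geq\tau-d(z,v)\geq\tau-\rho(z)$. Let $\emptyset\neq L\subseteq X(z)$, and let $R$ consist of the vertices of $M^+(z)$ to which no vertex of $L$ is joined. Then $|L|+|R|\leq\tau$: this is clear if $R=\emptyset$, and follows from (P2) otherwise. So the vertices of $L$ are joined to at least $|M^+(z)|-|R|\geq|L|-\rho(z)$ vertices of $M^+(z)$. The observation follows from the defect form of Hall's theorem.
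\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:links}]
For every link of $\cB$ that absorbs a leaf, we \emph{select} one such leaf. Disconnecting every member of $\cB$ that has at least two children from its children splits $\cB$ into at most $2\ell_\cB$ paths, which we call \emph{segments}. Every link lies in a segment.

Fix a segment, with bottom member $Q_0$ and top member $P_0$. The tails of the leaves selected by its links are pairwise disjoint subsets of $L_{Q_0}\setminus L_{P_0}$, and $|L_{Q_0}|<\tau$.

Consider a leaf $Z$ selected by a link $(P,Q)$ of this segment. We call it \emph{large} if $|L_Z|>\theta/2$. Otherwise, (P1) gives a center $z$ with $L_Z\subseteq B_z$, $L_Z\cap X(z)\neq\emptyset$ and $|L_Z|>\rho(z)/2$. This center is unique since the blocks are disjoint, and we call it the center of $Z$. In this case, $Z$ is \emph{local} if $a_z(y)\leq2\rho(z)$ for some $y\in R_Q$, and \emph{foreign} otherwise.

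\paragraph{Large and foreign leaves.}
We show that the segment selects fewer than $480$ of them. Let $Z$ be a foreign leaf with center $z$, selected by $(P,Q)$. By (P3), some $y\in R_Q$ has $a_z(y)>3\tau/4$. Since $L_Q\subseteq M^-(y)$, we get $|L_Q\cap X(z)|<\tau/4$, and so by (F1),
\begin{equation}\label{eq:foreign}
|L_Q\setminus X(z)|>\tau/4 .
\end{equation}
Every $v\in L_Q$ has $R_Q\subseteq M^+(v)$, so \eqref{eq:c3} and \eqref{eq:foreign} give $|R_Q\cap M^+(z)|\leq4\rho(z)$. For a vertex $v\in L_Z\cap X(z)$ we have $R_Q\subseteq R_Z\subseteq M^+(v)$, so $|R_Q\setminus M^+(z)|\leq\rho(z)$. Altogether,
\begin{equation}\label{eq:fsize}
|R_{Q_0}|\leq|R_Q|\leq5\rho(z)<10|L_Z| .
\end{equation}

Assume first that $|R_{Q_0}|>\theta/2$. Then every large or foreign leaf has more than $\theta/20=\tau/480$ vertices in its tail, so there are fewer than $480$ of them.

Assume now that $|R_{Q_0}|\leq\theta/2$. Denote the mirrors of $\rho$ and $X$ by $\bar\rho$ and $\bar X$. By the mirror of (P1), there are a mirror center $\bar z$ and a vertex $y_0\in R_{Q_0}\cap\bar X(\bar z)$, with $|R_{Q_0}|>\bar\rho(\bar z)/2$. By the mirror of \eqref{eq:scale},
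\[\bar\rho(y_0)\leq2\bar\rho(\bar z)<4|R_{Q_0}|\leq2\theta .\]
Let $Y=\bar X(y_0)$, so that $|Y|=\tau$ and $|M^-(y_0)\setminus M^-(y)|\leq2\theta$ for all $y\in Y$.

Consider again a foreign leaf $Z$ with center $z$. Since $L_Q\subseteq M^-(y_0)$, Inequalities \eqref{eq:c2} and \eqref{eq:foreign} show that every $y\in Y$ has
\[a_z(y)\geq|M^-(y)\setminus X(z)|>\tau/4-2\theta=\tau/6 .\]
By \eqref{eq:c1}, $|Y\cap M^+(z)|\leq6\theta$. Every $v\in L_Z$ lies in $B_z$, so $|Y\cap M^+(v)|\leq9\theta$, and hence $|Y\setminus M^+(v)|>\tau/2$. On the other hand, the mirror of \eqref{eq:c1} states that
\[\sum_{v\in M^-(y_0)}|Y\setminus M^+(v)|\leq\tau\bar\rho(y_0).\]
The tails of all foreign leaves of the segment lie in $L_{Q_0}\subseteq M^-(y_0)$. So together they contain at most $2\bar\rho(y_0)<8|R_{Q_0}|$ vertices. By \eqref{eq:fsize}, there are fewer than $80$ foreign leaves. There are also fewer than $48$ large leaves.

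\paragraph{Local leaves.}
Let $Z$ be a local leaf with center $z$, selected by $(P,Q)$. By \eqref{eq:c2},
\begin{equation}\label{eq:local}
|L_{P_0}\setminus X(z)|\leq|L_Q\setminus X(z)|\leq2\rho(z)\leq2\theta .
\end{equation}
Since $|L_{P_0}|>12\theta$ and the sets $X(\cdot)$ of distinct centers are disjoint, all local leaves of the segment have the same center $z$. Denote $D=\rho(z)$ and $X=X(z)$. The set $L_{P_0}$ contains a vertex $v\in X$, and $R_{P_0}\subseteq M^+(v)$, so $|R_{P_0}\setminus M^+(z)|\leq D$. As $P_0$ is deficient,
\[|L_{P_0}\cap X|+|R_{P_0}\cap M^+(z)|>\tau-3D .\]

Call a vertex $v$ \emph{held} if $\mu_z(v)$ is defined and lies in $R_{P_0}$. At most $D$ vertices of $M^+(z)$ lie outside the image of $\mu_z$, so at least $|R_{P_0}\cap M^+(z)|-D$ vertices are held. All of them lie in $X\setminus L_{P_0}$. Since $|X|=\tau$, fewer than $4D$ vertices of $X\setminus L_{P_0}$ are not held. Moreover, applying \eqref{eq:local} to the lowest link that selects a local leaf shows that the tails of the local leaves together have at most $2D$ vertices outside $X$.

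So these tails together contain fewer than $6D$ vertices that are not held, and each of them has more than $D/2$ vertices. Say that the segment \emph{owns} a local leaf $Z$ if more than half of the vertices of $L_Z$ are held. We conclude that fewer than $24$ local leaves of the segment are not owned by it.

\paragraph{Every leaf has at most one owner.}
Suppose that a leaf $Z$ with center $z$ is owned by two segments, with top members $P_1$ and $P_2$. Then some $v\in L_Z$ has $\mu_z(v)\in R_{P_1}\cap R_{P_2}$. So one of the top members, say $P_1$, is a descendant of the other. As $P_1$ is not in the second segment, it is a descendant of all members of that segment. If $(P,Q)$ is the link of the second segment that selects $Z$, then $\mu_z(v)\in R_{P_1}\subseteq R_Q\subseteq R_Z$. But $v\in L_Z$ is joined to $\mu_z(v)$ and $Z$ is deficient, a contradiction.

Summing over all segments, the number of links that absorb a leaf is at most $\ell_\cA+(480+24)\cdot2\ell_\cB$.
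\end{proof}

\subsection{Completing the Proof of Theorem~\ref{thm:step3}}

Assume for contradiction that $x_e<1/1024$ for all $e$. From now on we only consider edges of $E_x$. Fix one of the two forests. An edge \emph{starts} at a member $P$ if it covers $P$ and none of its children. It \emph{ends} at $P$ if it covers $P$ and no proper ancestor of $P$. Every edge that covers a member of the forest starts at exactly one member and ends at exactly one member. A link $(P,Q)$ is \emph{regular} if some edge starts at $P$ and some edge ends at $Q$. Let $g$ be the number of regular links, and let
\[j(P)=p(P)-\sum_{Q\text{ child of }P}p(Q),\qquad J=\sum_P\max\{j(P),0\}.\]

\begin{claim}\label{claim:tokens}
The forest has at most $J$ leaves and at most $g+3J$ members. At least $g+1023J$ edges cover a member of the forest.
\end{claim}
\begin{proof}
All members are tight. So the integer $j(P)$ equals the total $x$-value of the edges that start at $P$, minus the total $x$-value of the edges that end at its children. Every leaf has $j(P)=p(P)\geq1$. A link $(P,Q)$ that is not regular has $j(P)\neq0$: since $\chi(P)\neq\chi(Q)$, exactly one of these two edge sets is non-empty.

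At most $J$ members have $j(P)\geq1$. The sum of all values $j(P)$ is the total requirement of the roots, which is non-negative, so at most $J$ members have $j(P)\leq-1$. The number of members with at least two children is at most the number of leaves, and so it is at most $J$. Every other member is the parent in a regular link. This proves the first assertion.

At least one edge starts at the parent of every regular link. If $j(P)\geq1$, then at least $1024j(P)\geq1+1023j(P)$ edges start at $P$. Summing over all members proves the second assertion.
\end{proof}

We add subscripts to $g$ and $J$ to indicate the forest. Let $m_1$ be the number of edges that cover a member of $\cA$, and let $m_2=|E_x|-m_1$. By Claim~\ref{claim:tokens},
\[|\cA|\leq g_\cA+3J_\cA\leq m_1-1020J_\cA .\]
For every regular link $(P,Q)$ of $\cB$, pick an edge that ends at $Q$; these edges are distinct. By Observation~\ref{obs:absorb}, either the edge covers no member of $\cA$, or the link absorbs a leaf. By Lemma~\ref{lem:links} and Claim~\ref{claim:tokens}, $g_\cB\leq m_2+J_\cA+1008J_\cB$, and so
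\[|\cB|\leq m_2+J_\cA+1011J_\cB .\]
Since $|\cA|+|\cB|=|E_x|=m_1+m_2$, we obtain $1019J_\cA\leq1011J_\cB$. The mirror argument gives $1019J_\cB\leq1011J_\cA$. Hence $J_\cA=J_\cB=0$, both forests are empty, and $x=0$. This is impossible, since $\cP\neq\emptyset$. This completes the proof of Theorem~\ref{thm:step3}.

\appendix
\section{Proofs of Lemmas~\ref{lem:uncross} and~\ref{lem:cover}}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:uncross}]
For any pairs $P$ and $Q$, we have $p(P)+p(Q)=p(P\wedge Q)+p(P\vee Q)$ and, coordinate by coordinate,
\begin{equation}\label{eq:submod}
\chi(P)+\chi(Q)\geq\chi(P\wedge Q)+\chi(P\vee Q).
\end{equation}
Suppose that $P$ and $Q$ are tight and conflict. By assumption, $x(\delta(N))\geq p(N)$ for both $N\in\{P\wedge Q,P\vee Q\}$. It follows that equality holds in these two inequalities and in \eqref{eq:submod}. In particular, each such $N$ is either a tight member of $\cP$, or has $\chi(N)=0$.

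We next show that if a pair $Z$ conflicts with such an $N$ but not with $Q$, then it conflicts with $P$. Statements in parentheses are needed only for the relation ``cross''.
\begin{itemize}
\item Suppose that $Z\preceq Q$. Then $N=P\wedge Q$. If $Z$ were comparable with $P$, it would be comparable with $N$. Also, $L_Z$ meets $L_N\subseteq L_P$ (and $R_Z\supseteq R_Q$ meets $R_P$).
\item Suppose that $Z\succeq Q$. Then $N=P\vee Q$, and again $Z$ is incomparable with $P$. Also, $L_Z\supseteq L_Q$ meets $L_P$ (and $R_Z$ meets $R_N\subseteq R_P$).
\item Suppose that $L_Z\cap L_Q=\emptyset$. Then $N=P\vee Q$, and $L_Z$ meets $L_P$ (and $R_Z$ meets $R_N\subseteq R_P$). Moreover, $Z\preceq P$ would give $Z\preceq N$, and $Z\succeq P$ would make $L_Z$ meet $L_Q$.
\item (The case $R_Z\cap R_Q=\emptyset$ is the mirror of the previous one.)
\end{itemize}

Let $\cF'$ be a maximal family of tight pairs, no two of which conflict. Suppose that its vectors do not span $\chi(P)$ for some tight pair $P$, and choose such a $P$ that conflicts with the fewest members of $\cF'$. By maximality, $P$ conflicts with some $Q\in\cF'$. Since equality holds in \eqref{eq:submod}, one of $P\wedge Q$ and $P\vee Q$ is a tight pair whose vector is not spanned. It is comparable with $Q$, so by the previous paragraph it conflicts with fewer members of $\cF'$ than $P$ does. This is a contradiction. As $x$ is an extreme point, the vectors of the tight pairs span $\mathbb R^{E_x}$, and we let $\cF\subseteq\cF'$ be a basis.
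\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $P,Q\in\cP$ tail-cross, and let $N\in\{P\wedge Q,P\vee Q\}$. The pair $N$ is not covered by $H$, and its tail is a non-empty subset of a member of $\cC$. If $p(N)\geq1$, then $R_N\neq\emptyset$ since $|L_N|\leq\tau$, and so $N\in\cP$. Hence Lemma~\ref{lem:uncross} applies to the relation ``tail-cross''.

Let $x$ be an optimal extreme point of $\LP(\cP)$, computed by Claim~\ref{claim:sep}. The family $\cF$ is a forest, and the members covered by any edge form an upward path in it. So the non-singular matrix with rows $\chi(P)$, $P\in\cF$, is a network matrix, and it is totally unimodular. The requirements are integers, so $x$ is integral. Its support covers $\cP$ and costs at most $c\cdot x$. Finally, the restriction of $x^*$ to the edges $(u,y)$ with $u\in\bigcup_{C\in\cC}C$ is feasible for $\LP(\cP)$, which gives the bound on the cost.
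\end{proof}

\end{document}
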